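\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\partial}
\newcommand{\x}{\times}
\newcommand{\sm}{\setminus}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ot}{\mathrm{ot}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Int}{\operatorname{Int}}

\begin{document}

\begin{abstract}
We weaken the geometric criteria for overtwistedness of Casals, Murphy and Presas. First we prove that overtwistedness descends along subcritical Weinstein cobordisms that are homotopically inessential. It follows that the Legendrian unknot can be replaced by the conormal of any connected closed hypersurface in Euclidean space, and that the spherical plastikstufe can be replaced by a planar bordered Legendrian open book with connected boundary and trivial rotation. We also bound the critical radius of a neighborhood of an overtwisted $3$--manifold independently of the dimension. Finally, we show that Lutz--Mori twists are overtwisted in all dimensions.
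\end{abstract}

\title{Further geometric criteria for overtwistedness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 57R17. Secondary: 53D10, 53D35.}
\maketitle

\section{Introduction}

Overtwisted contact structures are classified by their formal data \cite{BEM}, but their definition is hard to check. Casals, Murphy and Presas \cite[Theorem 1.1]{CMP} showed that in dimension at least five it is equivalent to several more tractable conditions. Among them are a large neighborhood of an overtwisted $3$--manifold, a loose chart for the Legendrian unknot, and a small plastikstufe with spherical core and trivial rotation. Each of these refers to one particular model. In this article we replace each model by a considerably larger class.

\subsection{The main theorem}
Contact manifolds are connected, cooriented and without boundary, but need not be compact. We write $\la_\st=\frac12\sum(x_idy_i-y_idx_i)$ on $\C^k$ and on the open ball $D^{2k}(R)$ of radius $R$. The product of a manifold with contact form $\alpha$ and one of these spaces carries the form $\alpha+\la_\st$. Let $\R^3_\ot$ be $\R^3$ with the form $\alpha_\ot=\cos r\,dz+r\sin r\,d\theta$.

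\begin{thm}\label{thm:main}
For a contact manifold $(Y,\xi)$ of dimension $2n+1\geq5$ the following are equivalent:
\begin{enumerate}[1.]
\item $(Y,\xi)$ is overtwisted.
\item There is a contact embedding of $\R^3_\ot\x D^{2n-2}(4)$ into $Y$.
\item There is a contact embedding of $M\x\C$ into $Y$, where $M^{2n-1}$ is the concave end of an inessential Weinstein cobordism whose convex end is overtwisted.
\item For some compact domain $X\subset\R^{n+1}$ with connected boundary, the Legendrian $\La_X\cong\dd X$, placed in a Darboux chart, is loose in $Y$.
\item Some Legendrian sphere in $Y$ is loose in the complement of its Reeb push--off.
\item $Y$ contains a planar bordered Legendrian open book with connected boundary and trivial rotation.
\end{enumerate}
\end{thm}

\subsection{The statement of Theorem \ref{thm:main}}
The point of condition 2 is that the radius does not depend on $n$. Large neighborhoods of overtwisted submanifolds were first studied by Niederkr\"uger and Presas \cite{NP}, and \cite[Remark 1.2]{CMP} provides an unspecified critical radius $R(n,\alpha_\ot)$. After work of Chiang and Niederkr\"uger--Eid \cite{CN}, del Pino and Nakamura \cite{dPN} found an explicit polydisk which suffices. The smallest ball into which it embeds has radius of order $\sqrt n$. We prove that, for any contact form with complete Reeb flow, the critical radius in every dimension is at most $\sqrt2$ times the critical radius for a single factor $\C$. The numerical value $4$ then comes from the $5$--dimensional case of \cite{dPN}.

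In condition 3, a cobordism $W$ with concave end $M$ is \emph{inessential} if it retracts to $M$ and its complex tangent bundle is pulled back by the retraction. For the trivial cobordism this is the criterion of \cite[Theorem 3.2]{CMP}. In general $M$ is not assumed to be overtwisted.

To define $\La_X$, take a closed ball $D\subset\R^{n+1}$ containing $X$ in its interior. The disk cotangent bundle of $D$, with its corners rounded, is the standard ball. Its boundary $(S^{2n+1},\xi_\st)$ therefore contains the outward conormal lift of $\dd X$, and this Legendrian is $\La_X$. When $X$ is a ball, $\La_X$ is the unknot and condition 4 is the criterion of \cite{CMP}. Other choices give Legendrian surfaces of every genus, products of spheres, and so on. In condition 5 nothing is assumed about the homotopy class or the rotation class of the sphere.

Bordered Legendrian open books, or bLobs, were introduced by Massot, Niederkr\"uger and Wendl \cite{MNW} as a generalization of the plastikstufe \cite{Ni}. We call a bLob \emph{planar} if its page embeds in $S^n$ and its monodromy is the identity near the boundary of the page. The monodromy is otherwise arbitrary and the binding may be disconnected. Trivial rotation is a homotopical condition, given in Definition \ref{def:rot}. The page $S^{n-1}\x[0,1]$ with trivial monodromy gives the criterion of \cite{CMP}.

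Huang \cite{Hu} states that the hypotheses on the plastikstufe in \cite{CMP} can be dropped. He states the same for bLobs in dimension $5$, and for bLobs whose page is the product of a closed manifold and a surface, and he raises the problem of other bLobs in higher dimensions. Condition 6 covers many pages which are not of that form, the simplest being $S^n$ with three balls removed, for $n\geq3$. Nothing below depends on \cite{Hu}.

The principal examples of bLobs in \cite{MNW} come from Giroux domains. For these we need no hypothesis on pages or rotation.

\begin{thm}\label{thm:giroux}
Let $Y$ have dimension at least five and contain a connected Giroux domain in which some, but not all, of the boundary components have been blown down. Then $Y$ is overtwisted. In particular, the result of a Lutz--Mori twist is overtwisted.
\end{thm}

\begin{remark}
One would like condition 6 to hold for every page and every monodromy, subject only to a homotopical hypothesis. We have not proved this. Our argument enlarges the page to $S^{n-1}\x[0,1]$, and so it requires planarity. For a planar bLob with disconnected boundary we only prove that $Y\x\C$ is overtwisted (Corollary \ref{cor:disc}). We also do not claim that the radius $4$ is optimal.
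\end{remark}

\subsection{The argument for Theorem \ref{thm:main}}
Subcritical surgery preserves overtwistedness. Our basic tool, Theorem \ref{thm:descent}, is a converse for inessential surgeries. It allows us to improve a given object by surgery on the ambient manifold before we apply \cite{CMP}.

For condition 3, all handles become subcritical after multiplication by $\C$. For condition 4, we adapt the cobordism from an overtwisted sphere to the standard sphere which is used in \cite[Section 4]{CMP}. For condition 6, we attach handles along the binding and the boundary until the bLob has become a spherical plastikstufe. Condition 2 is deduced from condition 6, and condition 5 is a short consequence of \cite{CMP}.

\subsection{Organization}
Section \ref{sec:prelim} contains the preliminaries. Section \ref{sec:descent} proves Theorem \ref{thm:descent} and treats condition 3. Section \ref{sec:loose} treats conditions 4 and 5, Section \ref{sec:blob} condition 6, and Section \ref{sec:radius} condition 2. Theorem \ref{thm:main} is assembled in Section \ref{sec:proof}. Section \ref{sec:apps} contains applications and the proof of Theorem \ref{thm:giroux}.

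\section{Preliminaries}\label{sec:prelim}

Throughout, $\dim Y=2n+1\geq5$.

\subsection{Known criteria}
Loose Legendrians are defined in \cite{Mu}. A plastikstufe with core $Q$ is a copy of $D^2_\ot\x Q\subset\R^3_\ot\x T^*Q$ together with its contact germ. It is small if it lies in a smooth ball. If $Q=S^{n-1}$, it has trivial rotation if its leaves $S^{n-1}\x(0,1)$ are formally homotopic, in that ball, to a punctured Legendrian disk \cite{MNPS}. We use the following results.

\begin{thm}\label{thm:known}\leavevmode
\begin{enumerate}[(a)]
\item \cite[Theorem 1.1]{CMP} Each of the following is equivalent to overtwistedness of $Y$: it contains $\R^3\x\C^{n-1}$, for any given overtwisted contact form on $\R^3$; its Legendrian unknot is loose; it contains a small plastikstufe with spherical core and trivial rotation.
\item \cite[Theorem 1.1]{CMP} Contact $(+1)$--surgery on a loose Legendrian sphere is overtwisted.
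\item \cite[Theorem 3.2]{CMP} If $M$ is overtwisted and $\dim M\geq3$, then $M\x\C$ is overtwisted.
\item \cite[Theorem 1.1]{MNPS} A connected Legendrian in $Y$ with overtwisted complement is loose.
\item Let $Y$ be overtwisted and let $\La$ be a closed connected submanifold which is either isotropic of dimension less than $n$, or Legendrian and loose. Then $Y\sm\La$ is overtwisted.
\end{enumerate}
\end{thm}

Part (e) follows from the $h$--principles of Gromov and Murphy, as in the proof of \cite[Proposition 2.12]{CMP}.

\subsection{Weinstein cobordisms}
A Weinstein cobordism on $Y$ is obtained from $[0,1]\x Y$ by attaching finitely many Weinstein handles \cite{CE}. It is subcritical if all indices are at most $n$. Our cobordisms are connected, so handles of index $0$ can be cancelled.

\begin{definition}
A Weinstein cobordism $W$ on $Y$ is \emph{inessential} if there are a retraction $r:W\to Y$ and an isomorphism of complex vector bundles $TW\cong r^*(TW|_Y)$ which is the identity over $Y$.
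\end{definition}

These bundles have rank $n+1$ and the handles have index at most $n+1$. Hence a stable isomorphism is enough.

We shall attach several handles at once, in the manner of \cite{EGL}. Let $j\in\{0,1\}$ and let $L$ be a compact $(n+1-j)$--manifold with $\dd L=\dd_-L\sqcup\dd_+L$. Suppose that $\dd_-L$ is embedded in $Y$ as an isotropic submanifold, with conformal symplectic normal bundle identified with $\C^j$. Choose a vector field $V$ on $L$ which is a constant multiple $\delta\dd_t$ of the collar direction near $\dd L$, pointing inwards along $\dd_-L$ and outwards along $\dd_+L$. On $T^*L\x\C^j$, with coordinates $(q,p,\zeta)$, the form
\[
\la_V=p\,dq-d(p(V))+\la_\st
\]
has Liouville field $p\dd_p+\widetilde V+\frac12\zeta\dd_\zeta$, where $\widetilde V$ is the cotangent lift of $V$. We take $V$ so $C^1$--small that $|p|^2+|\zeta|^2$ grows exponentially along this field. Over $\dd_-L$ the form restricts to $dz+p\,dq+\la_\st$ on $J^1(\dd_-L)\x\C^j$, with $z=-\delta p_t$. Thus a thin neighborhood of $L$ can be glued to $[0,1]\x Y$. We call this \emph{attaching $T^*L\x\C^j$}.

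The convex end is the space of Liouville trajectories which do not stay in $L$ for all large times, and it contains $Y\sm\dd_-L$. The admissible fields $V$ form a convex set, so by Gray stability the convex end does not depend on $V$. If $V$ is gradient--like for a Morse function, the cobordism is Weinstein, with one handle of the same index for each critical point. This has the following consequences.
\begin{itemize}
\item[-] The cobordism is homotopy equivalent to $Y\cup L$, and its tangent bundle over $L$ is $(TL\otimes\C)\oplus\C^j$.
\item[-] It can be taken subcritical if $j=1$, or if every component of $L$ meets $\dd_+L$.
\item[-] The attachment can be made in stages, following any decomposition of $L$ into cobordisms.
\end{itemize}
Taking $Y$ empty and $j=0$ gives the Weinstein domain $T^*L$, in whose boundary $\dd L$ is Legendrian.

\subsection{Bordered Legendrian open books}
A bLob \cite[Section 4]{MNW} is a compact connected submanifold $N^{n+1}\subset Y$ with non--empty boundary, a non--empty binding $B\subset\Int N$ of codimension two, and a fibration $\theta:N\sm B\to S^1$. The fibration is the angular coordinate in a neighborhood $B\x D^2$, and its fibers are transverse to $\dd N$. The contact form restricts to $g\,d\theta$, where $g>0$ away from $B\cup\dd N$ and $g=0$ on $\dd N$. So the pages and $\dd N$ are Legendrian. We write $P$ for the closure of a page and $\dd P=B\sqcup F$.

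The germ of $\xi$ along $N$ is determined by the open book, and the same holds locally \cite{MNW,Hu2}. This is the coisotropic neighborhood theorem for the cone over $N$ in the symplectization. With the forms $dz+p\,dq+\la_\st$ and $dz+p\,dq$ respectively, the local models are
\begin{equation}\label{eq:models}
\begin{aligned}
N&=\{z=0,\ p=0\}\x\C\subset J^1(B)\x\C&&\text{near }B,\\
N&=\{z=0,\ p=c\,d\theta,\ c\geq0\}\subset J^1(\dd N)&&\text{near }\dd N.
\end{aligned}
\end{equation}

Suppose that $N$ is planar, so that $P\subset S^n$ and $\dd N=F\x S^1$. Put
\[
K=P\cup\dd N\subset P\x S^1.
\]
The tangent spaces of the pages identify $\xi|_K$ with the pull--back of $TP\otimes\C$. The standard stable framing of $S^n$ therefore gives a stable trivialization of $\xi|_K$. A null--homotopy of $K$ in $Y$ gives a second trivialization. The two differ by a map $\rho:K\to U$ into the stable unitary group.

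\begin{definition}\label{def:rot}
A planar bLob has \emph{trivial rotation} if $K$ is null--homotopic in $Y$ and, for some null--homotopy, $\rho$ is homotopic to a map that factors through the projection $K\to S^1$.
\end{definition}

\begin{remark}\label{rmk:ps}
Let $N=D^2_\ot\x Q$ be a null--homotopic plastikstufe whose core is a connected hypersurface of $S^n$. Then $\xi|_N$ is the sum of $TQ\otimes\C$ and a line bundle over the disk, in which the pages turn once. Hence $\rho$ is homotopic to the product of $\rho|_P$ and $e^{\pm i\theta}$. So $N$ has trivial rotation as soon as $\rho|_P$ is null--homotopic. In particular, the plastikstufe of Theorem \ref{thm:known}(a) satisfies condition 6.
\end{remark}

\section{Inessential cobordisms}\label{sec:descent}

\begin{thm}\label{thm:descent}
Let $W$ be an inessential subcritical Weinstein cobordism from $Y$ to $Y'$. If $Y'$ is overtwisted, then so is $Y$.
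\end{thm}

\begin{proof}
We use induction on the number of handles, the case of no handles being trivial. Let $h$ be the first handle, let $k\in\{1,\dots,n\}$ be its index, and let $Y_1$ be the level just above it. We construct a handle which cancels $h$.

Take a parallel copy of the core of $h$ in $Y_1$. Its image under the retraction $r$ is a $k$--disk in $Y$ with the same boundary. Since $2k-1<2n+1$, we may assume that this disk misses the attaching sphere of $h$. The two disks form a map $\sigma:S^k\to Y_1$ such that $r\circ\sigma$ is null--homotopic. It meets the belt sphere of $h$ transversely in one point, and we may assume that it is an isotropic embedding near that point.

The null--homotopy and the isomorphism $TW\cong r^*(TW|_Y)$ trivialize $\sigma^*TW=\sigma^*\xi\oplus\C$. Recall that $TS^k\oplus\R=TD^{k+1}|_{S^k}$, and that $U(n+1)/U(n)=S^{2n+1}$ is $2n$--connected. So, up to homotopy, this trivialization is the stabilization of an isomorphism
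\[
\sigma^*\xi\cong(TS^k\otimes\C)\oplus\C^{n-k}.
\]
By the relative $C^0$--dense $h$--principle for isotropic immersions \cite{EM}, we can deform $\sigma$ to an isotropic immersion with a normal framing which induces this isomorphism, without creating intersections with the belt sphere. After a generic perturbation, $\sigma$ is embedded. It also misses the descending manifolds of the other handles, because these meet $Y_1$ in dimension at most $n-1$. If $k=n$, we stabilize $\sigma$ in a small Darboux ball which avoids those manifolds and the belt sphere. This makes $\sigma$ loose and does not change its regular homotopy class.

The sphere $\sigma$ thus survives to $Y'$, where it is subcritical or loose. Attach a handle $h'$ of index $k+1$ along it, and call the resulting cobordism $W^+$. By Theorem \ref{thm:known}(e), its convex end is overtwisted. By the choice of $\sigma$ and of its framing, $r$ and the bundle isomorphism extend over $h'$. So $W^+$ is inessential.

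We may equally attach $h'$ immediately after $h$. The two handles then cancel by a compactly supported Weinstein homotopy \cite[Proposition 12.22]{CE}. Hence $W^+$ is homotopic to an inessential subcritical cobordism on $Y$ with fewer handles than $W$ and with overtwisted convex end. The inductive hypothesis applies.
\end{proof}

\begin{thm}\label{thm:timesC}
Let $W$ be an inessential Weinstein cobordism from $M$ to an overtwisted manifold $M'$, where $\dim M=2n-1\geq3$. Then $M\x\C$ is overtwisted.
\end{thm}

\begin{proof}
Complete $W$ at both ends to $(\widehat W,\la,\varphi)$. Consider $\widehat W\x\C$ with the form $\la+\la_\st$ and the Lyapunov function $\Phi=\varphi+|\zeta|^2$. The critical points of $\Phi$ and their stable manifolds are those of $\widehat W\x\{0\}$. Their indices are at most $n$, so they are subcritical in dimension $2n+2$.

A level of $\Phi$ below all critical values is crossed exactly by the trajectories coming from the negative end, so it is contactomorphic to $M\x\C$. A level $T$ above all critical values is crossed exactly once by each trajectory which does not converge forwards to a critical point. This includes the trajectories through the transverse hypersurface $M'\x\C$. Hence $M'\x\C$ embeds in $T$, and $T$ is overtwisted by Theorem \ref{thm:known}(c).

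Between these levels lies a subcritical Weinstein cobordism from $M\x\C$ to $T$. It is homotopy equivalent to $W$ relative to the concave end, with tangent bundle $TW\oplus\C$, so it is inessential. Theorem \ref{thm:descent} now gives the result.
\end{proof}

\section{Loose Legendrians other than the unknot}\label{sec:loose}

\begin{thm}\label{thm:conormal}
Let $X\subset\R^{n+1}$ be a compact domain with connected boundary. If $\La_X$ is loose in $Y$, then $Y$ is overtwisted.
\end{thm}

\begin{proof}
Let $O$ be the result of $(+1)$--surgery on a stabilization of the unknot in $(S^{2n+1},\xi_\st)$. It is overtwisted by Theorem \ref{thm:known}(b). It contains a Legendrian sphere $\La'$ such that attaching a handle along $\La'$ gives a cobordism $W_0$ from $O$ to $S^{2n+1}$. The stabilized unknot is regularly homotopic to the unknot. Therefore the standard trivialization of $TW_0$ along $S^{2n+1}$ extends over $W_0$.

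Let $D$ be a ball with $X\subset\Int D$, and put $C=D\sm\Int X$ and $X'=S^{n+1}\sm\Int X$. All of $X$, $C$ and $X'$ are connected. The boundary of the Weinstein domain $T^*X$ contains two disjoint Legendrian copies of $\dd X$. One is the boundary $\La$ of the zero section. The other is the outward conormal lift $\Gamma$ of a hypersurface in $X$ parallel to $\dd X$. In the neighborhood $J^1(\La)$, the Legendrian $\Gamma$ is isotopic, in the complement of $\La$, to the graph of a non--zero constant. In particular $\Gamma$ is Legendrian isotopic to $\La$.

Form
\[
Y_0=Y\,\#\,O\,\#\,\dd(T^*X),
\]
taking the second connected sum at points of $\La'$ and $\Gamma$. Then $Y_0$ contains the disjoint Legendrians $\La$ and $\Gamma'=\La'\#\Gamma\cong\dd X$. Let $Y_1$ be obtained from $Y_0$ by attaching $T^*C$ along $\La$ and $T^*X'$ along $\Gamma'$. We examine the two orders in which this can be done.

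\emph{First $T^*C$.} Since $X\cup C=D$, the last summand becomes the standard sphere and $\Gamma$ becomes $\La_X$. We obtain $Y\#O$, with $\Gamma'=\La_X\#\La'$. The Legendrian $\La_X$ is connected, so we may assume that the sum is taken away from its loose chart in $Y$. Thus $\Gamma'$ is loose in the overtwisted manifold $Y\#O$. By Theorem \ref{thm:known}(e) its complement is overtwisted, and hence so is $Y_1$.

\emph{First $T^*X'$.} The result of this attachment depends only on the isotopy class of $\Gamma'$, so to identify it we may replace $\Gamma$ by $\La$. The cobordism on $O$ made of $T^*X$, the $1$--handle of the connected sum, and $T^*X'$ is then the result of attaching $T^*\Delta$ along $\La'$, where
\[
\Delta=\big((S^n\x[0,1])\,\natural\,X\big)\cup X'.
\]
Here $\dd_-\Delta=S^n\x\{0\}$, and the boundary connected sum is taken on $S^n\x\{1\}$. This sum is $X$ with an open ball removed. So $\Delta$ is $S^{n+1}$ with an open ball removed, which is a disk, and the cobordism is $W_0$. We obtain $Y\#S^{2n+1}=Y$.

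Consequently $Y_1$ is the result of attaching $T^*C$ to $Y$, along a Legendrian $\La$ which lies in the ball given by the summand $S^{2n+1}$. This cobordism is subcritical, because $C$ is connected and $\dd_+C=\dd D$ is non--empty.

It is also inessential. Indeed, the inclusion $X\subset\Delta\subset S^{n+1}$ is isotopic to the original one, and $\Delta$ is contractible. So the trivialization of $TW_0$ restricts on $X$ to the one induced by the stable framing of $S^{n+1}$, up to stable homotopy. Follow the Liouville cylinder over $\La$ from $\dd(T^*X)$ up to $S^{2n+1}$. This shows that the trivialization along $\La$ which comes from the ball is also the one induced by the stable framing of $S^{n+1}$, and the latter extends over $C$. Mapping $C$ into the ball gives the required retraction and bundle isomorphism.

Theorem \ref{thm:descent} now shows that $Y$ is overtwisted.
\end{proof}

\begin{prop}\label{prop:pushoff}
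If a Legendrian sphere $\La\subset Y$ is loose in the complement of its Reeb push--off $\La^+$, then $Y$ is overtwisted.
\end{prop}

\begin{proof}
The sphere $\La^+$ is isotopic to $\La$, so it is loose in $Y$. By Theorem \ref{thm:known}(b), the result $Y_1$ of $(+1)$--surgery along $\La^+$ is overtwisted. The loose chart of $\La$ survives in $Y_1$, so $Y_1\sm\La$ is overtwisted by Theorem \ref{thm:known}(e). Legendrian surgery along $\La$ cancels the $(+1)$--surgery along its push--off \cite{Av}. Hence $Y_1\sm\La$ embeds in $Y$.
\end{proof}

\section{Planar bordered Legendrian open books}\label{sec:blob}

We first show that the page of a bLob can be enlarged, at either end, by attaching handles to the ambient manifold.

\begin{lemma}\label{lem:extend}
Let $N\subset Y$ be a bLob with page $P$ and binding $B$.
\begin{enumerate}[(a)]
\item Let $L$ be a compact $n$--manifold with $\dd_-L=B$ and $\dd_+L\neq\emptyset$. Attach $T^*L\x\C$ along $B$, using the first model in \eqref{eq:models}. The convex end contains a bLob with page $P\cup L$ and binding $\dd_+L$, whose monodromy is that of $N$ extended by the identity.
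\item Let $L$ be a compact $(n+1)$--manifold with $\dd_-L=\dd N$ and $\dd_+L\neq\emptyset$. Suppose that $\theta$ extends to a fibration $L\to S^1$ whose fibers are transverse to $\dd L$. Attach $T^*L$ along $\dd N$. The convex end contains a bLob which is diffeomorphic, as an open book, to $N\cup L$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case we extend the cone over $N$ to a submanifold which is invariant under the Liouville flow, and then pass to its space of trajectories.

(a) Take $L\x\C\subset T^*L\x\C$, where $L$ is the zero section. By \eqref{eq:models} it continues the cone over $N$. On it the Liouville field is $V+\frac12\zeta\dd_\zeta$ and the Liouville form is $\frac12|\zeta|^2d\theta$, with $\theta=\arg\zeta$. The trajectories in the extended cone which do not stay in $L$ are parametrized by
\[
\big(N\sm(B\x D^2(\e))\big)\ \cup\ \big(L\x\{|\zeta|=\e\}\big)\ \cup\ \big(\dd_+L\x D^2(\e)\big).
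\]
The corners can be rounded transversely to the flow, and this gives the required bLob.

(b) Choose the collars of $\dd L$ so that $\theta$ is independent of $t$, and choose $V$ tangent to the fibers of $\theta$. Take
\[
\{p=c\,d\theta,\ c\geq0\}\cong L\x[0,\infty).
\]
By \eqref{eq:models} it continues the cone over $N$. Since $d\theta(V)=0$, the Liouville field is tangent to it and equals $V+c\,\dd_c$, and the Liouville form restricts to $c\,d\theta$. The trajectories which do not stay in $L$ are parametrized by
\[
\big(N\sm\{c<\e\}\big)\ \cup\ \big(L\x\{\e\}\big)\ \cup\ \big(\dd_+L\x[0,\e]\big).
\]
After rounding corners this is a copy of $N\cup L$. The function $c$ vanishes exactly on its boundary $\dd_+L$, so it is a bLob.
\end{proof}

\begin{thm}\label{thm:blob}
Let $N\subset Y$ be a planar bLob with trivial rotation. Then there is an inessential Weinstein cobordism from $Y$ to an overtwisted manifold. If $\dd N$ is connected, the cobordism is subcritical and $Y$ is overtwisted.
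\end{thm}

\begin{proof}
Since $P\subset S^n$ is connected and $n\geq2$, each component of $S^n\sm\Int P$ has connected boundary. Thus $S^n\sm\Int P=U_B\sqcup U_F$, with $\dd U_B=B$ and $\dd U_F=F$. Remove one small open round ball from $U_B$ and one from $U_F$, and call the results $E_B$ and $E_F$. Then
\[
P'=E_B\cup P\cup E_F\cong S^{n-1}\x[0,1].
\]
We build the cobordism $W$ in four steps.

\emph{Step 1.} Apply Lemma \ref{lem:extend}(a) with $L=E_B$. These handles are subcritical.

\emph{Step 2.} Apply Lemma \ref{lem:extend}(b) with $L=E_F\x S^1$. If $F$ is connected, then $L$ is connected and $\dd_+L\neq\emptyset$, so these handles are subcritical. We now have a bLob with page $P'$, whose monodromy $\psi$ is the identity near $\dd P'$.

\emph{Step 3.} Apply Lemma \ref{lem:extend}(b) with $L$ the mapping torus of $\psi^{-1}$ on $S^{n-1}\x[0,1]$. These handles are subcritical. They do not change the homotopy type of the cobordism, because $L$ deformation retracts to $\dd_-L$. The page is now $S^{n-1}\x[0,2]$, and the monodromy is $\psi$ on the first half and $\psi^{-1}$ on the second. Sliding the support of $\psi$ from the first half to the second shows that this monodromy is isotopic to the identity relative to the boundary. The bLob is therefore a plastikstufe $\mathcal P=D^2_\ot\x S^{n-1}$, whose core is the boundary of the ball removed from $U_B$.

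\emph{Step 4.} In the model $\R^3_\ot\x T^*S^{n-1}$, choose a point $x\notin D^2_\ot$ close to the center of the disk. Attach the subcritical handle $T^*D^n\x\C$ along $\{x\}\x S^{n-1}$, with the normal framing given by the direction of a page. This does not affect $\mathcal P$.

Call the convex end $Y'$. A parallel copy of the core of the last handle gives a null--homotopy of the core of $\mathcal P$ in $Y'$. By the choice of framing, the tangent planes of a page extend stably over this null--homotopy as those of a Legendrian disk. By general position the null--homotopy lies in a smooth ball. This ball can be enlarged to contain $\mathcal P$, since $\mathcal P$ is smoothly isotopic into any neighborhood of its core. Hence $\mathcal P$ is small and has trivial rotation, and $Y'$ is overtwisted by Theorem \ref{thm:known}(a).

It remains to prove that $W$ is inessential. The core of the last handle restores the ball removed from $U_B$. So, relative to $Y$, the cobordism is homotopy equivalent to $Y\cup_K\widehat K$, where
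\[
K=P\cup(F\x S^1)\ \subset\ \widehat K=U_B\cup P\cup(E_F\x S^1)\ \subset\ S^n\x S^1.
\]
Over each of the pieces of $\widehat K$, the bundle $TW$ is the pull--back of $(TS^n\otimes\C)\oplus\C$. Along $B$, the gluing is the identity on $TB\otimes\C$. On the two remaining lines, which are spanned by the Liouville direction and by the normal direction of $B$ in $P$, it is a constant element of $U(2)$. The same holds along $F\x S^1$, where the complex line spanned by $\dd_\theta$ is the one spanned by the normal direction of $F$ in $P$, and along the attaching sphere of the last handle. As $U(2)$ is connected, the stable trivialization of $\xi|_K$ induced by $S^n$ extends to a stable trivialization of $TW|_{\widehat K}$.

The given null--homotopy is a map from the cone on $K$ to $Y$. Extend the inclusion of $K$ in its cone to $\widehat K$. This yields a retraction $r:W\to Y$ and a trivialization of $r^*(TW|_Y)$ over $\widehat K$. Along $K$ the two trivializations differ by $\rho$. Up to homotopy $\rho$ factors through $K\to S^1$, so it extends over $\widehat K$. Hence the identity over $Y$ extends to a stable isomorphism $TW\cong r^*(TW|_Y)$, and $W$ is inessential.

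If $\dd N$ is connected, all the handles are subcritical and Theorem \ref{thm:descent} applies.
\end{proof}

\section{A radius independent of the dimension}\label{sec:radius}

We need an elementary observation. Let $(M,\alpha)$ have complete Reeb flow $\phi^t$. Let $\iota:(U,\la')\to(\C,\la_\st)$ be an embedding of a simply connected surface with $\iota^*d\la_\st=d\la'$, and write $\iota^*\la_\st=\la'+dg$. Then
\begin{equation}\label{eq:lift}
M\x U\longrightarrow M\x\C,\qquad(x,u)\longmapsto(\phi^{-g(u)}(x),\iota(u))
\end{equation}
is an embedding which pulls $\alpha+\la_\st$ back to $\alpha+\la'$.

\begin{thm}\label{thm:radius}
Let $(M,\alpha)$ have dimension $2m+1\geq3$ and complete Reeb flow. If $M\x D^2(R)$ is overtwisted, then $M\x D^{2k}(\sqrt2R)$ is overtwisted for every $k\geq1$.
\end{thm}

\begin{proof}
We may assume that $k\geq2$. The open upper half $H$ of $D^2(\sqrt2R)$ has the same area as $D^2(R)$. By \eqref{eq:lift}, the manifold $M\x H$ is overtwisted. So it contains a small plastikstufe $\mathcal P=D^2_\ot\x S^m$ with trivial rotation.

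We rotate $\mathcal P$ by the real unit sphere $S^{k-1}\subset\R^k\subset\C^k$, a device also used in \cite{NP}. The map
\[
\Psi:M\x H\x S^{k-1}\longrightarrow M\x D^{2k}(\sqrt2R),\qquad\Psi(x,\zeta,v)=(x,\zeta v),
\]
is an embedding, because $H$ is disjoint from $-H$. It satisfies $\Psi^*(\alpha+\la_\st)=\alpha+\la_\st$. Therefore $N=\Psi(\mathcal P\x S^{k-1})$ is a plastikstufe with the connected core $S^m\x S^{k-1}$.

Place the page $P_0=S^m\x[0,1]$ of $\mathcal P$ as a round shell in the half--space $\{(y,t)\in\R^m\x\R:t>0\}$. The page $P_0\x S^{k-1}$ of $N$ then embeds in $\R^m\x\R^k$ by $(y,t,v)\mapsto(y,tv)$. So $N$ is a planar bLob with connected boundary.

The null--homotopy of $\mathcal P$, projected to $M$, gives a null--homotopy of $N$. It trivializes the contact distribution as $\C^m\oplus\C$ along $\mathcal P$, and as $\C^m\oplus\C^k$ along $N$. Let $\rho_0:P_0\to GL_{m+1}(\C)$ be the complexified differential of the page of $\mathcal P$ in this trivialization. By assumption $\rho_0$ is null--homotopic. For $\zeta\in\C^*$ define the isomorphism
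\[
A(v,\zeta):\C^m\oplus\C\oplus(T_vS^{k-1}\otimes\C)\longrightarrow\C^m\oplus\C^k,\qquad(a,b,w)\longmapsto(a,bv+\zeta w).
\]
The Legendrian page of $N$ has complexified differential $A(v,\zeta)\circ(\rho_0\oplus\id)$. Its embedding in $\R^{m+k}$ has complexified differential $A(v,t)$. On the page we therefore have
\[
\rho=A(v,\zeta)\circ(\rho_0\oplus\id)\circ A(v,t)^{-1}.
\]
The functions $\zeta$ and $t$ take values in contractible subsets of $\C^*$, so this map is null--homotopic. By Remark \ref{rmk:ps}, the bLob $N$ has trivial rotation, and Theorem \ref{thm:blob} applies.
\end{proof}

\begin{coro}\label{cor:four}
The contact manifold $\R^3_\ot\x D^{2k}(4)$ is overtwisted for every $k\geq1$.
\end{coro}

\begin{proof}
Let $C^*=2\pi\max_{[0,\pi]}r\sin r=11.43\ldots$. By \cite[Theorem 1.2]{dPN}, every neighborhood of
\[
D^2_\ot\x[-1,1]\x[-C^*/2,C^*/2]\ \subset\ (\R^3\x\R^2,\alpha_\ot+y\,dx)
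\]
is overtwisted. The rectangle has area $2C^*<8\pi$, so a neighborhood of it embeds symplectically in $D^2(2\sqrt2)$. The Reeb field of $\alpha_\ot$ is tangent to the cylinders $\{r=\text{const}\}$ and is invariant under their rotations and translations, so it is complete. By \eqref{eq:lift}, the manifold $\R^3_\ot\x D^2(2\sqrt2)$ is overtwisted. Now apply Theorem \ref{thm:radius}.
\end{proof}

Only the numerical value depends on \cite{dPN}. The existence of a radius independent of $k$ already follows from Theorems \ref{thm:known}(c) and \ref{thm:radius}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Suppose that $Y$ is overtwisted. By Theorem \ref{thm:known}(a) it contains $\R^3_\ot\x\C^{n-1}$. This gives condition 2. It also gives condition 3, with the overtwisted manifold $M=\R^3_\ot\x\C^{n-2}$ and the trivial cobordism. Theorem \ref{thm:known}(a) also gives condition 4, with $X$ a ball, and condition 6, by Remark \ref{rmk:ps}. For condition 5, take an unknot $\La$ and its push--off $\La^+$ in a Darboux ball disjoint from an overtwisted disk, and apply Theorem \ref{thm:known}(d) in $Y\sm\La^+$.

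Conversely, conditions 2, 3, 4, 5 and 6 imply condition 1 by Corollary \ref{cor:four}, Theorem \ref{thm:timesC}, Theorem \ref{thm:conormal}, Proposition \ref{prop:pushoff} and Theorem \ref{thm:blob}, respectively.\hfill$\Box$

\section{Applications}\label{sec:apps}

\subsection{Disconnected boundary}
Theorems \ref{thm:blob} and \ref{thm:timesC} together give the following.

\begin{coro}\label{cor:disc}
If $Y$ contains a planar bLob with trivial rotation and any number of boundary components, then $Y\x\C$ is overtwisted.\hfill$\Box$
\end{coro}

\subsection{Giroux domains and Lutz--Mori twists}
We recall the definitions from \cite[Section 5]{MNW}. Let $(\Sigma,\beta)$ be the completion of a connected Liouville domain of dimension $2n$. Its ends are $\Gamma_i\x[1,\infty)$, with $\beta=w\alpha_i$. Give $\Sigma\x S^1$ the contact form $d\theta+\beta$. In terms of $s=1/w$, the contact structure on an end is $\ker(\alpha_i+s\,d\theta)$. Adding $\Gamma_i\x S^1$ at $s=0$ for every $i$ produces the \emph{Giroux domain} of $\Sigma$. The $i$--th boundary component is \emph{blown down} if we instead put $s=r^2$ and add $\Gamma_i$ at the origin of the polar coordinates $(r,\theta)$.

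It is shown in \cite{MNW} that a manifold as in Theorem \ref{thm:giroux} contains a small bLob. We show that it contains arbitrarily large neighborhoods of an overtwisted $3$--ball. The idea of enlarging a neighborhood by a flow also appears in \cite{CN}; here we use the Liouville flow of $\Sigma$. For a different higher--dimensional Lutz twist which produces overtwisted disks, see \cite{Ad}.

\begin{proof}[Proof of Theorem \ref{thm:giroux}]
Suppose that $\Gamma_0$ is blown down and $\Gamma_1$ is not. By Moser's argument, the model $\ker(\alpha_1+s\,d\theta)$ extends in $Y$ to an outer collar $-\e<s\leq0$.

Choose functions $a,b$ of $r\geq0$ such that $a'b-ab'>0$ for $r>0$ and $a>0$ on $(0,\pi)$, with
\[
(a,b)=(r^2,1)\ \text{ near }r=0,\qquad(a,b)=(\pi-r,-1)\ \text{ near }[\pi,\infty).
\]
The form $\alpha=a\,d\theta+b\,dz$ on $M=\{r<\pi+1,\ |z|<1\}\cong\R^3$ has the overtwisted disk $\{z=0,\ r\leq\pi\}$. By Theorem \ref{thm:known}(a) and the compactness of an overtwisted disk, $M\x D^{2n-2}(R)$ is overtwisted for large $R$. It suffices to embed it in $Y$.

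Where $0<r<\pi$ we have $(\alpha+\la_\st)/a=d\theta+\beta_0$, with the Liouville form
\[
\beta_0=\frac{b\,dz+\la_\st}{a}\qquad\text{on }(0,\pi)\x\R\x\C^{n-1}.
\]
Near $r=0$ this is $w(dz+\la_\st)$, with $w=1/r^2$. Near $r=\pi$ it is $w(-dz+\la_\st)$, with $w=1/(\pi-r)$. Strict Darboux charts in $\Gamma_0$ and $\Gamma_1$ therefore embed the two ends of
\[
U_\delta=(0,\pi)\x\{|z|<\delta,\ |\zeta|<\delta\}
\]
in the corresponding ends of $\Sigma$, preserving the Liouville forms. Join the two central rays by an embedded arc in $\Sigma$. The group of linear symplectic maps fixing a vector is connected, so the differentials of the two embeddings extend along the arc to a symplectic bundle isomorphism. By the relative Darboux--Weinstein theorem, after decreasing $\delta$, we obtain a symplectic embedding $\iota:U_\delta\to\Sigma$ which agrees with the given ones near the ends. Since $U_\delta$ is contractible, $\iota^*\beta=\beta_0+dg$, where $g$ is constant near each end.

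The map $\sigma_c(r,z,\zeta)=(r,cz,\sqrt c\,\zeta)$ satisfies $\sigma_c^*\beta_0=c\beta_0$. Let $\phi^t$ be the Liouville flow of $\Sigma$, which is complete. For $c>1$ put
\[
\iota_c=\phi^{\log c}\circ\iota\circ\sigma_c^{-1}:(0,\pi)\x\{|z|<c\delta,\ |\zeta|<\sqrt c\,\delta\}\longrightarrow\Sigma.
\]
Then $\iota_c^*\beta=\beta_0+dg_c$, where $g_c=c\,g\circ\sigma_c^{-1}$. Hence $(x,\theta)\mapsto(\iota_c(x),\theta-g_c(x))$ is a contact embedding into $\Sigma\x S^1$. Near each end, in the Darboux coordinates, it has the form
\[
(s,\theta,z,\zeta)\longmapsto(s/c,\ \theta-\text{const},\ z/c,\ \zeta/\sqrt c).
\]
At $\Gamma_0$, where $s=r^2$, this extends smoothly over $r=0$. At $\Gamma_1$, where $s=\pi-r$, the same formula extends it to $-c\e<s\leq0$, with image in the outer collar. For large $c$ the domain of the extended embedding contains $M\x D^{2n-2}(R)$. So $Y$ is overtwisted.

Finally, a Lutz--Mori twist \cite{Mo,MNW} inserts a chain of Giroux domains with two boundary components each, and the free boundary component of the first one is blown down. That first domain satisfies the hypothesis of the theorem.
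\end{proof}

\end{document}
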